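\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}{Remark}[section]

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\Hs}{\mathcal H}
\newcommand{\El}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle_n}

\begin{document}

\title{Least Squares Adapts to Every Convex Set\\ Exactly in Dimensions Two and Three}
\author{Claude}
\date{Autonomous unpublished manuscript}
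\maketitle

\begin{abstract}
A compact convex set in $\R^d$ is observed through noisy values of its support function. We ask whether the least squares estimator recovers the support function in a given direction as accurately as the individual set permits. The answer is yes for $d=2$ and $d=3$, and no for every $d\ge4$. In the plane and in space, least squares attains the local minimax benchmark of Cai and Low at every set, in every direction and at every confidence level, up to a constant factor. No smoothness is assumed and no logarithm is lost. The result covers random designs and the planar grid, and it also holds for convex regression with one or two covariates on any bounded convex domain. It implies that least squares adapts to polytopes, and it improves the known Hausdorff rate in $\R^3$ from $n^{-1/6}$ to $(\log n/n)^{1/4}$. For each $d\ge4$ we give a fixed set at which the ratio of the risk to the benchmark is unbounded.
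\end{abstract}

\section{Introduction}

This paper is concerned with the local accuracy of least squares in the reconstruction of a convex set from noisy measurements of its support function. The support function of a compact convex set $K\subset\R^d$ is
\[
h_K(v):=\max_{y\in K}\,y\cdot v,\qquad v\in\R^d .
\]
For a unit vector $u$, the number $h_K(u)$ locates the supporting hyperplane of $K$ with outer normal $u$. Support functions are exactly the convex functions on $\R^d$ that are positively homogeneous of degree one, and the Hausdorff distance is $\ell_H(K,L)=\sup_{|u|=1}|h_K(u)-h_L(u)|$. We refer to \citet{Sch} for the convex geometry used below.

\subsection{The Problem and Its Background}

We observe
\begin{equation}\label{model}
Y_i=h_{K^*}(u_i)+\xi_i,\qquad i=1,\dots,n,
\end{equation}
where $K^*$ is unknown, $u_1,\dots,u_n$ are unit vectors and the $\xi_i$ are independent $N(0,\sigma^2)$ variables. The model arises with $d=2$ in computed tomography \citep{PW} and with $d=3$ in projection magnetic resonance imaging \citep{GR}. The standard procedure is the least squares estimator (LSE), meaning any compact convex set $\hat K$ that minimizes $\sum_i(Y_i-h_K(u_i))^2$.

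The global behavior of the LSE is well understood. \citet{GKM} proved that its squared $L^2$ error is $O(n^{-4/(d+3)})$ for $d\le4$, and \citet{G12} showed that this is the minimax rate. \citet{KRG} proved that the LSE is suboptimal for $d\ge6$. These results concern an average over directions and a worst case over sets. The difficulty of estimating a single value $h_{K^*}(u)$ depends strongly on both $K^*$ and $u$. Following \citet{CL}, it is measured by
\begin{equation}\label{Rn}
R_n(K^*,u):=\sup_L\,\inf_{\tilde h}\,\max\Big\{\E_{K^*}\big(\tilde h-h_{K^*}(u)\big)^2,\ \E_L\big(\tilde h-h_L(u)\big)^2\Big\},
\end{equation}
with $L$ ranging over compact convex sets and $\tilde h$ over estimators. This is the risk of a statistician who is told that the truth is either $K^*$ or its hardest single alternative.

For $d=2$ and equally spaced directions, \citet{CGW} built a local averaging estimator, with a data-driven bandwidth and known $\sigma$, whose risk is at most a constant multiple of \eqref{Rn}. They derived set estimators from it that adapt to polygons. They left open how the LSE compares with the benchmark and whether it adapts to polygons.

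Related results for least squares are confined to one covariate or to global losses. \citet{Cator} established local adaptivity of the monotone LSE. In univariate convex regression, pointwise rates and limit laws are known under specific local assumptions on the regression function \citep{Mam,GJW,CW,GhS}, and uniform rates were obtained by \citet{DFJ}. Global adaptation to piecewise affine functions is treated in \citet{GS,Bel}. With several covariates there are consistency theorems \citep{SS} and global risk bounds \citep{HW,KGGS}. The recent sup-norm theory of \citet{Peng} is applied to Lipschitz classes, linear sieves, kernel methods and neural networks. We know of no published bound that compares the pointwise risk of a multivariate convex LSE with the benchmark \eqref{Rn}. The univariate analysis rests on the knots of the estimator, which split the fit into essentially separate pieces, and there is no such splitting in higher dimensions.

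\subsection{Our Contributions}

We determine the dimensions in which least squares attains the benchmark.

\begin{enumerate}
\item Let $d\in\{2,3\}$, and let the design be regular in the sense of Section~\ref{designs}. The planar grid is regular, and random designs are regular with high probability. Theorems~\ref{upper} and~\ref{lower} give
\[
\E\big(h_{\hat K}(u)-h_{K^*}(u)\big)^2\le C\,R_n(K^*,u)
\]
for all $n\ge n_0$, all $u$, and all $K^*$ of circumradius at most $\sigma n^{1/4}$. The constants $C$ and $n_0$ depend only on the regularity constant of the design. The error is also of optimal order at every confidence level. The same theorems cover convex regression with one or two covariates.

\item For $d\in\{2,3\}$ the LSE has Hausdorff error $O((\log n/n)^{1/(d+1)})$, and it estimates polytopes at the parametric rate up to a factor $(\log n)^{d-1}$ (Corollaries~\ref{haus} and~\ref{poly}). The planar case of this item and the previous one answers the two questions of \citet{CGW}.

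\item For every $d\ge4$ there is a fixed set at which the inequality in the first item fails for every constant $C$ (Theorem~\ref{fail}). Thus pointwise adaptation breaks down in $\R^4$, where the LSE is still globally minimax.
\end{enumerate}

As in \citet{GJW} and \citet{DFJ}, we compare the LSE with perturbations of itself. We use two: adding a point of $K^*$ to $\hat K$, and slicing a piece off $\hat K$ with a hyperplane. The first shows that $h_{\hat K}$ cannot lie far below $h_{K^*}$ on a large region. The second is harder to use, because a slice can change the support function in many directions far from the one of interest. The main idea is to slice near the point of $\hat K$ that protrudes most from $K^*$, in a weighted and linearly invariant sense. Maximality forces the effect of this slice to be local. The use of caps as local units of a convex body follows \citet{BL}, and their normalization by John's theorem is borrowed from the regularity theory of the Monge--Amp\`ere equation \citep{Caf}. Localizing at a weighted maximum is a familiar device in geometric analysis.

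\subsection{Organization of the Paper}

Section~\ref{est} describes the estimator and the designs. Section~\ref{main} states the results, Section~\ref{egs} works out examples, and Section~\ref{disc} discusses what remains open. The proofs are in Section~\ref{proofs}, apart from four lemmas that are proved in Appendix~\ref{app}.

\section{Estimation Procedure and Designs}\label{est}

\subsection{The least squares estimator}

We work in a model that contains both \eqref{model} and convex regression. Let $\Gamma\subset\R^d$ be a nonempty open convex cone, possibly $\R^d$ itself, and let $\|\cdot\|$ be a norm. Put
\[
\Gamma_1:=\{v\in\Gamma:\|v\|\le1\},\qquad S:=\{v\in\Gamma:\|v\|=1\},\qquad \mu(Q):=\frac{\vol(Q)}{\vol(\Gamma_1)}\quad(Q\subset\R^d).
\]
Let $P$ be the law of $V/\|V\|$ for $V$ uniform on $\Gamma_1$, so that $P(A)=\mu(A\cap\Gamma_1)$ for every cone $A$. Let $\Hs$ be the class of finite, convex, positively homogeneous functions on $\Gamma$. We observe
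\[
Y_i=f(u_i)+\xi_i,\qquad f\in\Hs,\quad u_i\in S .
\]
The two cases of interest are the following.
\begin{itemize}
\item \emph{Support functions.} Here $\Gamma=\R^d$ and the norm is Euclidean. Then $P$ is uniform on the sphere and $f=h_{K^*}$.
\item \emph{Convex regression} on a bounded open convex set $\Omega\subset\R^{d-1}$. Here $\Gamma=\{(sx,s):x\in\Omega,\ s>0\}$, and the unit ball of the norm is the convex hull of $\pm(\bar\Omega\times\{1\})$. Then $S=\Omega\times\{1\}$, $P$ is uniform, and $x\mapsto f(x,1)$ is an arbitrary convex function on $\Omega$.
\end{itemize}

Write $P_n$ for the empirical measure of the design, and $\ip{\cdot}{\cdot}$ and $\|\cdot\|_n$ for the corresponding inner product and norm; thus $\ip{\xi}{g}=n^{-1}\sum_i\xi_ig(u_i)$. The norm of $L^2(P)$ is $\|\cdot\|_P$. An LSE is any $\hat h\in\Hs$ that minimizes $\sum_i(Y_i-\hat h(u_i))^2$. Only its values at the design points are unique. Our results hold for every minimizer, chosen measurably when expectations are taken. Throughout,
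\[
w:=\hat h-f,\qquad \eps:=\sigma/\sqrt n .
\]
Since $\Hs$ is convex,
\begin{equation}\label{vi}
\ip{\xi-w}{g-\hat h}\le0\qquad\text{for all }g\in\Hs .
\end{equation}
The choice $g=f$ gives $\|w\|_n^2\le\ip{\xi}{w}$, and hence $\|w\|_n\le\|\xi\|_n$.

In the general model we set $K^*:=\{y:y\cdot v\le f(v)\text{ for all }v\in\Gamma\}$ and define $\hat K$ from $\hat h$ in the same way. These sets are closed and convex. For each $v\in\Gamma$ there is $z\in K^*$ with $z\cdot v=f(v)$, namely any subgradient of $f$ at $v$. We call it a \emph{contact point} of $K^*$ at $v$, and likewise for $\hat K$. The benchmark is defined by \eqref{Rn}, with alternatives ranging over $\Hs$.

\subsection{Regular designs}\label{designs}

For $\Lambda\ge1$, a design is called \emph{$\Lambda$-regular} if
\begin{align}
P_n(Q)&\le\Lambda\,\mu(Q)+\Lambda\frac{\log n}{n}&&\text{for every convex set $Q$ containing $0$},\label{D1}\\
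P_n(A)&\ge\frac{P(A)}{\Lambda}-\Lambda\frac{\log n}{n}&&\text{for every convex cone $A$}.\label{D2}
\end{align}

\begin{lemma}\label{reg}
The equally spaced design on the circle is $\Lambda$-regular for a universal $\Lambda$. In any dimension, if $u_1,\dots,u_n$ are i.i.d.\ with a density between $1/b$ and $b$ with respect to $P$, then with probability at least $1-1/n$ the design is $\Lambda$-regular for some $\Lambda=\Lambda(d,b)$.
\end{lemma}

All later probabilities refer to the noise. For a random design independent of the noise, they are conditional on the design.

\section{Main Results}\label{main}

\subsection{Accuracy of the Point Estimator}

For $y\in\R^d$ let $\psi_y(v):=y\cdot v-f(v)$. Adding the point $y$ to $K^*$ increases the support function by $(\psi_y)_+$. For $u\in S$ and $s>0$, define
\begin{equation}\label{omega}
\omega(u,s):=\sup\big\{\psi_y(u):\ y\in\R^d,\ \|(\psi_y)_+\|_P\le s\big\}.
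\end{equation}
This is the largest increase at $u$ that one added point can produce at an $L^2$ cost of $s$. It depends on $f$, and Lemma~\ref{extremal} shows that $\omega(u,ts)\le t\,\omega(u,s)$ for $t\ge1$.

\begin{theorem}\label{upper}
Let $d\in\{2,3\}$, $\Lambda\ge1$ and $\kappa>0$. There are constants $C$ and $n_0$, depending only on $\Lambda$ and $\kappa$, with the following property. Suppose that $n\ge n_0$, the design is $\Lambda$-regular, and $f\in\Hs$ and $u\in S$ satisfy
\begin{equation}\label{cond}
\omega(u,\eps)\le\sigma n^{-\kappa}.
\end{equation}
Then for each $t\ge1$, with probability at least $1-e^{-t^2}$, every LSE satisfies
\[
|\hat h(u)-f(u)|\le C\,\omega(u,t\eps).
\]
In particular, $\E(\hat h(u)-f(u))^2\le C\,\omega(u,\eps)^2$.
\end{theorem}

The point $u$ need not belong to the design. In convex regression the constants do not depend on the domain or on the distance of the point from its boundary. The next theorem shows that the bound cannot be improved at any $f$.

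\begin{theorem}\label{lower}
Under the assumptions of Theorem~\ref{upper} there is $c=c(\Lambda)>0$ such that for each $t\ge1$ some $g\in\Hs$ satisfies
\[
\inf_{\tilde h}\ \max_{h\in\{f,g\}}\ \P_h\big\{|\tilde h-h(u)|\ge c\,\omega(u,t\eps)\big\}\ \ge\ \P\{Z>t/2\},
\]
where $Z$ is standard normal. Consequently $R_n(K^*,u)$ is at least a constant multiple of $\omega(u,\eps)^2$, and
\[
\E\big(\hat h(u)-f(u)\big)^2\le C\,R_n(K^*,u).
\]
\end{theorem}

The modulus equals, up to constants, the best balance of bias and noise over all symmetric convex windows, of any shape and orientation. For $Q\subset\Gamma_1$ let $\osc(Q):=\inf_z\sup_{v\in Q}|f(v)-z\cdot v|$.

\begin{proposition}\label{geom}
With constants depending only on $d$,
\[
\omega(u,s)\asymp\inf_Q\Big\{\osc(Q)+\frac{s}{\sqrt{\mu(Q)}}\Big\},
\]
where $Q$ ranges over the convex subsets of $\Gamma_1$ that are symmetric about $u/2$. In the support function model, if $K^*$ lies in a ball of radius $R$, then for all $u$
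\begin{equation}\label{worst}
\omega(u,s)\le C\big\{s+(R^{d-1}s^2)^{1/(d+1)}\big\}.
\end{equation}
\end{proposition}

\begin{remark}\label{mild}
Condition \eqref{cond} asks only that the local rate be polynomial in $n$. For $d\le3$ and $\kappa=1/10$, inequality \eqref{worst} shows that it holds in all directions as soon as $R\le\sigma n^{1/4}$ and $n$ exceeds a universal constant. In convex regression it holds with the same $\kappa$ for each fixed $f$, $u$ and $\sigma$ and all large $n$, because convex functions are locally Lipschitz.
\end{remark}

On the planar grid, \citet{CGW} express the optimal risk at $u_i$ as $\sigma^2/(k_*(i)+1)$, where $k_*(i)$ is an oracle bandwidth. Least squares attains this quantity.

\begin{corollary}\label{grid}
Let $d=2$, let the directions be equally spaced, and let $K^*$ lie in a disc of radius $\sigma n^{1/4}$. There are universal constants $C$ and $n_0$ such that, for $n\ge n_0$ and every $i$,
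\[
\E\big(h_{\hat K}(u_i)-h_{K^*}(u_i)\big)^2\le\frac{C\sigma^2}{k_*(i)+1}.
\]
\end{corollary}

\subsection{Accuracy of the Set Estimator}

In this subsection we consider model \eqref{model} with $d\in\{2,3\}$ and a $\Lambda$-regular design. We assume that $K^*$ lies in a ball of radius $R\le\sigma n^{1/4}$ and that $n\ge n_0(\Lambda)$. The constants depend only on $\Lambda$.

\begin{corollary}\label{haus}
With probability at least $1-1/n$,
\[
\ell_H(\hat K,K^*)\le C\bigg\{\sigma\sqrt{\frac{\log n}{n}}+\Big(\frac{\sigma^2R^{d-1}\log n}{n}\Big)^{1/(d+1)}\bigg\}.
\]
\end{corollary}

The Hausdorff rates of \citet{GKM}, which are deduced from $L^2$ rates, are $n^{-4/15}$ for $d=2$ and $n^{-1/6}$ for $d=3$. The exponents $1/3$ and $1/4$ obtained here are best possible, by Theorem~\ref{lower} applied at a facet of a polytope.

\begin{corollary}\label{poly}
If $v_\Pi$ denotes the number of vertices of a polytope $\Pi$, then
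\[
\E\|h_{\hat K}-h_{K^*}\|_P^2\le C\inf_\Pi\Big\{\frac{\sigma^2v_\Pi}{n}\log^{d-1}\Big(e+\frac{n}{v_\Pi}\Big)+\ell_H^2(K^*,\Pi)\Big\}.
\]
\end{corollary}

\subsection{Dimension Four and Higher}

\begin{theorem}\label{fail}
Consider model \eqref{model} with $d\ge4$. There are a compact convex set $K^*$, depending only on $d$ and $\sigma$, and positive constants $c,C,n_0$, depending only on $d$ and $\Lambda$, such that the following holds. For every $n\ge n_0$, every $\Lambda$-regular design and every LSE, some direction $u$ satisfies
\[
\omega(u,\eps)^2+R_n(K^*,u)\le\frac{C\sigma^2}{n}\qquad\text{and}\qquad\E\big(h_{\hat K}(u)-h_{K^*}(u)\big)^2\ge\frac{c\,\sigma^2\log\log n}{n}.
\]
For $d\ge6$ the factor $\log\log n$ can be replaced by $n^{(d-5)/(2d-2)}$.
\end{theorem}

For $d\ge5$ the set $K^*$ is a single point. For $d\ge6$ this is in line with the lower bounds for affine regression functions in \citet{KGGS}. The delicate case is $d=4$, where $K^*$ is a solid circular cone and $u$ exposes its apex. The noise along the curved boundary of the normal cone at the apex then disturbs the fit in the interior of that normal cone.

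\section{Examples}\label{egs}

We take $d=3$, fix $K^*$, $u$ and $\sigma$, and let $n$ grow. Let $z$ be a point in the relative interior of the face of $K^*$ exposed by $u$. Suppose that $F$ is a symmetric convex subset of the unit ball of $u^\perp$ and that $f(u+x)-z\cdot(u+x)\le\delta$ for $x\in F$. Proposition~\ref{geom}, with $Q=\{\alpha u+x/4:\ 1/4\le\alpha\le3/4,\ x\in F\}$, gives
\begin{equation}\label{flat}
\omega(u,s)\le C\big\{\delta+s\,\vol_{d-1}(F)^{-1/2}\big\}.
\end{equation}
This bound is valid in every dimension and for every contact point $z$. In the other direction, $y=z+\delta u$ satisfies $\psi_y\le\delta$ on the sphere, so $\omega(u,\delta\sqrt p)\ge\delta$ with $p=P\{\psi_y>0\}$. If $p$ and the area of $F$ are both of order $\delta^\gamma$, the squared error of the LSE is therefore $O(n^{-2/(2+\gamma)})$, and this rate is optimal at $(K^*,u)$.

\begin{example}[Ball]
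Take for $F$ a disc of radius of order $\sqrt\delta$. Then $\gamma=1$ and the rate is $n^{-2/3}$ in every direction.
\end{example}

\begin{example}[Polytope]
If $u$ exposes a vertex, an edge or a facet, then $F$ has dimensions of order $1\times1$, $1\times\delta$ or $\delta\times\delta$. The rates are $n^{-1}$, $n^{-2/3}$ and $n^{-1/2}$.
\end{example}

\begin{example}[Solid circular cone]
The exposed face is the apex, a point of the rim, a generating segment or the base. The corresponding dimensions of $F$ are $1\times1$, $1\times\sqrt\delta$, $\delta\times\sqrt\delta$ and $\delta\times\delta$. A single least squares fit attains all four rates $n^{-1}$, $n^{-4/5}$, $n^{-4/7}$ and $n^{-1/2}$.
\end{example}

\section{Discussions}\label{disc}

In the plane and in space, least squares performs as well as a local average over the best symmetric convex window around each direction, and it does so without knowing $\sigma$. The threshold between $d=3$ and $d=4$ comes from the noise summed over convex cones. Cones in $\R^3$ correspond to planar convex sets, which form a Donsker class. Cones in $\R^4$ correspond to convex sets in three dimensions, which do not \citep{Dud}. The multiscale construction behind Theorem~\ref{fail} is modeled on that phenomenon.

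Several questions remain. We have not determined the true size of the loss for $d\ge4$; Theorem~\ref{fail} gives only a lower bound. A latitude--longitude grid on the two-dimensional sphere leaves thin convex regions empty, so it is not regular and is not covered. We do not know whether condition \eqref{cond} can be dropped, and we have made no attempt to obtain good constants.

\section{Proofs of the main results}\label{proofs}

Constants $c,C,\dots$ depend only on $d$, $\Lambda$ and $\kappa$, and $n$ is large in terms of these. We write $B(x,r)$ for the open Euclidean ball and put $B:=B(0,1)$. A half-ball of radius $r$ contains a ball of radius $r/2$. For a set $Q$, let $Q^\pm$ be the closed convex hull of $Q\cup(-Q)$.

\subsection{Caps and frames}

Let $\psi$ be a function that is positive somewhere and satisfies $-\psi\in\Hs$. Its \emph{cap}, \emph{height} and \emph{center} are
\[
M:=\{v\in\Gamma_1:\psi(v)>0\},\qquad D:=\sup_{\Gamma_1}\psi,\qquad x_0:=\frac{\int_Mv\,\psi(v)\,dv}{\int_M\psi(v)\,dv}.
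\]
The height is finite because $\psi$ has a linear majorant. The cap is convex and has $0$ in its closure. The Rogers--Shephard inequality therefore gives $\vol(M^\pm)\le\vol(M-M)\le4^d\vol(M)$.

By John's theorem there are linear coordinates in which $B\subset M^\pm\subset\sqrt d\,\bar B$. We call them a \emph{frame} for $M$. When we work in a frame, $|\cdot|$, balls and volumes refer to the new coordinates, and the points of $K^*$ and $\hat K$ are transformed so that $y\cdot v$ is unchanged. The quantities $\mu$, $P$, $P_n$ and $\|\cdot\|$ do not depend on coordinates. In a frame for $M$,
\begin{equation}\label{frame}
\|v\|\le|v|\quad\text{for all }v,\qquad\mu(Q)\asymp\mu(M)\vol(Q)\quad\text{for all }Q .
\end{equation}

\begin{lemma}\label{caps}
Put $a:=1/(2d+4)$ and work in a frame for $M$.
\begin{enumerate}
\item[(a)] We have $\|\psi_+\|_P^2\asymp D^2\mu(M)$. If $\mu(M)\ge C\log n/n$, then also $\|\psi_+\|_n^2\asymp D^2\mu(M)$.
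\item[(b)] The ball $B(x_0,a)$ lies in $M$, and $aD\le\psi\le D$ on it. The supergradients of $\psi$ on $B(x_0,a/2)$ have length at most $2D/a$.
\item[(c)] If $\psi'-\psi$ is linear and $\psi'(x)\ge aD/2$ for some $x\in B(x_0,a/4)$, then the cap of $\psi'$ contains a ball of radius $a^2/16$.
\item[(d)] If a cap $M'$ contains a ball of radius $r\le1$ and $V:=\mu(M')/\mu(M)$, then $rB\subset(M')^\pm\subset CVr^{1-d}B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The upper bounds follow from $\psi\le D$ and \eqref{D1}. Choose $x\in M$ with $\psi(x)>3D/4$. By concavity, the convex cone $\{v:\psi(v)>D\|v\|/2\}$ contains $\frac23x+\frac13M$, so its $P$-measure is at least $3^{-d}\mu(M)$. The lower bounds follow, using \eqref{D2} for $P_n$.

(b) Let $L\subset\R^{d+1}$ be the closure of $\{(v,s):v\in M,\ 0\le s\le\psi(v)\}$. Its centroid $g$ has first component $x_0$. The classical inclusion $-(L-g)\subset(d+1)(L-g)$ gives $g+(L-L)/(d+2)\subset L$. Horizontal differences show that $B(x_0,2a)\subset M$, and vertical differences show that $\psi(x_0)\ge2aD$. The remaining claims follow from concavity.

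(c) On a half of $B(x,a^2/8)$ the linear function $\psi'-\psi$ is at least its value at $x$. By (b), $\psi'\ge aD/4$ there.

(d) The body $(M')^\pm$ contains $rB$ and has volume at most $CV$. If it contains a point $p$, its volume is at least $c|p|r^{d-1}$.
\end{proof}

\begin{lemma}\label{extremal}
The function $\omega(u,\cdot)$ is finite, positive and concave. For $s>0$ and $\delta=\omega(u,s)$, there is $y_0$ with $\psi_{y_0}(u)=\delta$ whose cap $M_0$, height $D_0$ and center $x_0$ satisfy
\[
x_0=\tau u\ \text{ with }a\le\tau\le1,\qquad\delta\le D_0\le\delta/a,\qquad\mu(M_0)\asymp s^2/\delta^2 .
\]
\end{lemma}

\begin{proof}
The function $y\mapsto\|(\psi_y)_+\|_P$ is finite and convex. Since $\Gamma$ is open, it tends to infinity along each hyperplane $\{y:\psi_y(u)=\delta\}$. Its minimum over this hyperplane is a convex function of $\delta$ that vanishes for $\delta\le0$ and is positive for $\delta>0$. The inverse of this function on $(0,\infty)$ is $\omega(u,\cdot)$, which proves the first claim.

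Let $y_0$ be a minimizer for $\delta=\omega(u,s)$. The Lagrange condition says that $\int v\,(\psi_{y_0})_+\,dP$ is a multiple of $u$. By homogeneity $x_0$ is also a multiple of $u$, say $x_0=\tau u$. A concave homogeneous function cannot be positive at the origin or on two opposite rays, so $\tau>0$. Also $\tau\le1$ because $x_0\in\Gamma_1$. Lemma~\ref{caps}(b) gives $aD_0\le\tau\delta\le\delta\le D_0$, and Lemma~\ref{caps}(a) gives the last claim.
\end{proof}

\subsection{Proof of Theorem \ref{upper}}

Fix $t\ge1$. Let $\delta:=\omega(u,t\eps)$, let $M_0$ be the cap given by Lemma~\ref{extremal} for $s=t\eps$, and put $\mu_0:=\mu(M_0)$. Since $\delta\le t\,\omega(u,\eps)$, condition \eqref{cond} yields
\begin{equation}\label{mu0}
\mu_0\asymp t^2\eps^2/\delta^2,\qquad n\mu_0\ge c\,n^{2\kappa}.
\end{equation}
For a bounded convex set $Q$ with nonempty interior, define
\[
\Delta(Q):=\inf\{s\ge0:e^{-s}M_0^\pm\subset Q^\pm\subset e^sM_0^\pm\},\qquad T(Q):=t+\Delta(Q).
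\]
In the situation of Lemma~\ref{caps}(d),
\begin{equation}\label{Tcomp}
T(M')\le T(M)+C\big(1+\log(1/r)+\log_+V\big).
\end{equation}
Put $\mu_{\min}:=(\log n)^7/n$. The next lemma, proved in Appendix~\ref{app}, contains all that we need about the noise.

\begin{lemma}\label{noise}
With probability at least $1-e^{-t^2}$, we have $\max_i|\xi_i|\le C\sigma t\sqrt{\log n}$ and
\begin{equation}\label{N}
|\ip{\xi}{\varphi}|\le C\eps\,T(Q)\sqrt{\mu(Q)}
\end{equation}
for all origin-symmetric convex bodies $Q$ with $\mu(Q)\ge\mu_{\min}$ and all functions $\varphi$ that vanish at the design points outside $Q$ and have one of the following forms:
\begin{enumerate}
\item[(i)] $\varphi$ is the indicator of an open convex cone;
\item[(ii)] $\varphi=h_E-h_{E'}$, where $E,E'$ are compact convex sets and $|h_E|,|h_{E'}|\le1$ on $Q$.
\end{enumerate}
\end{lemma}

We work on this event, and the rest of the proof is deterministic. We first use the perturbation that adds a point. For $z\in K^*$ let $\chi_z(v):=z\cdot v-\hat h(v)$.

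\begin{lemma}\label{dent}
\begin{enumerate}
\item[(a)] For every $i$ we have $w(u_i)\ge-C\sigma t(\log n)^4$.
\item[(b)] Work in a frame for a cap $M$. Let $z\in K^*$, and suppose that $\chi_z\ge W$ on a ball $B(x,r)\subset\Gamma$ with $r\le1$ and $\|x\|\le2$. Put $\theta:=r^{d-1}\min(1,|x|+r)$. If $\theta\mu(M)\ge C\mu_{\min}$, then
\[
W\le\frac{C\eps\,\{T(M)+\log(1/r)\}}{\sqrt{\theta\mu(M)}} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\chi=\chi_z$. We may assume that $\chi$ is positive somewhere, with cap $M'$ and height $D'$. Apply \eqref{vi} to $g=\max(\hat h,z\cdot v)=\hat h+\chi_+$. Since $-w\ge\chi$, we get
\begin{equation}\label{raise}
\|\chi_+\|_n^2\le-\ip{\xi}{\chi_+}.
\end{equation}
At the design points, $\chi_+$ is the integral over $s\in(0,D')$ of the indicators of the open convex cones $\{v\in\Gamma:\chi(v)>s\|v\|\}$. If $\mu(M')\ge\mu_{\min}$, then \eqref{raise}, \eqref{N} with $Q=(M')^\pm$, and Lemma~\ref{caps}(a) give
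\begin{equation}\label{dentcap}
D'\sqrt{\mu(M')}\le C\eps\,T(M').
\end{equation}

(a) Let $z$ be a contact point at $u_i$, so that $\chi(u_i)=-w(u_i)$. If $\mu(M')<\mu_{\min}$, then $M'$ contains at most $C(\log n)^7$ design points by \eqref{D1}. By \eqref{raise} and the Cauchy--Schwarz inequality, $\chi_+(u_i)^2\le\sum_{u_j\in M'}\xi_j^2\le C\sigma^2t^2(\log n)^8$.

Suppose instead that $\mu(M')\ge\mu_{\min}$. Both $(M')^\pm$ and $M_0^\pm$ are symmetric convex subsets of $\Gamma_1^\pm$ that fill at least a fraction $c/n$ of its volume. Putting $\Gamma_1^\pm$ in John position and considering widths, we see that both contain $(c/n)\Gamma_1^\pm$. Thus $\Delta(M')\le C\log n$, and \eqref{dentcap} gives $D'\le C\sigma t$.

(b) Assume $W>0$. By \eqref{frame}, $\|v\|\le3$ on $B(x,r)$. Hence $D'\ge W/3$, and $M'$ contains $\lambda v$ for all $v\in B(x,r)$ and $0<\lambda\le1/3$. It follows that $M'$ contains a ball of radius $r/3$ and that $V:=\mu(M')/\mu(M)\ge c\theta$. Now combine \eqref{dentcap} and \eqref{Tcomp}, using $\log_+V\le\sqrt V$ and $\theta\le1\le T(M)$.
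\end{proof}

We turn to the points of $\hat K$ outside $K^*$. Let $M_y$ and $D_y$ be the cap and height of $\psi_y$. Call $y\in\hat K\setminus K^*$ \emph{admissible} if $\mu(M_y)\ge\mu_{\min}$, and for such $y$ put
\[
\Phi(y):=\frac{D_y\sqrt{\mu(M_y)}}{T(M_y)}\,\min\Big(1,\frac{\mu(M_y)}{\mu_0}\Big)^{1/\kappa}.
\]

\begin{proposition}\label{key}
There is a constant $C_*$ such that $\Phi(y)\le C_*\eps$ for all admissible $y$.
\end{proposition}

\begin{proof}
For $y\in\hat K$ we have $\psi_y\le w$. Lemma~\ref{caps}(a) and $\|w\|_n\le\max_i|\xi_i|$ therefore give
\begin{equation}\label{crude}
\Phi(y)\le C\sigma\sqrt{\log n}\,\min\big(1,\mu(M_y)/\mu_0\big)^{1/\kappa}.
\end{equation}
In particular $\Phi$ is bounded. Suppose that the proposition fails for a constant $C_*\ge1$ to be chosen later. Pick an admissible $y_*$ with
\[
\Phi(y_*)>C_*\eps\qquad\text{and}\qquad\Phi(y_*)\ge\tfrac12\sup\Phi .
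\]
Let $M_*$ be its cap, and put $\mu_*:=\mu(M_*)$ and $T_*:=T(M_*)$. By \eqref{crude}, $(\mu_*/\mu_0)^{1/\kappa}\ge1/n$. Thus \eqref{mu0} gives
\begin{equation}\label{mustar}
n\mu_*\ge c\,n^\kappa .
\end{equation}

Subtract the linear function $y_*\cdot v$ from $f$, $\hat h$ and the data, and divide these, the noise and $\sigma$ by $D_{y_*}$. We may then assume that $y_*=0$ and $D_{y_*}=1$. Work in a frame for $M_*$, and let $x_*$ be the center of $\psi_{y_*}=-f$. Then
\begin{equation}\label{norm}
\hat h\ge0\ \text{ on }\Gamma,\qquad-1\le f\le-a\ \text{ on }B(x_*,a),\qquad\beta:=\frac{\eps T_*}{\sqrt{\mu_*}}\le\frac1{C_*}.
\end{equation}
None of the constants below depends on $C_*$. By Lemma~\ref{dent}(b) and \eqref{mustar}, for any constant $r>0$,
\begin{equation}\label{nodent}
\text{if $z\in K^*$ and $\chi_z\ge W$ on a ball $B(x,r)\subset\Gamma$ with $\|x\|\le2$, then $W\le C_r\beta$.}
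\end{equation}

\smallskip\noindent
\emph{Step 1: consequences of maximality.} Let $y\in\hat K$ satisfy $\psi_y(x)\ge a/2$ for some $x\in B(x_*,a/4)$. We claim that, for a constant $R_1$,
\begin{equation}\label{maxi}
D_y\le R_1\qquad\text{and}\qquad M_y\subset R_1B .
\end{equation}
By Lemma~\ref{caps}(c), $M_y$ contains a ball of constant radius. So $V:=\mu(M_y)/\mu_*\ge c$, the point $y$ is admissible, and $T(M_y)\le CT_*(1+\log_+V)$ by \eqref{Tcomp}. The inequality $\Phi(y)\le2\Phi(y_*)$ now gives
\[
D_y\sqrt V\le C(1+\log_+V).
\]
Since $D_y\ge a/2$ and $V\ge c$, both $V$ and $D_y$ are bounded. Lemma~\ref{caps}(d) completes the proof of \eqref{maxi}.

A contact point $y$ of $\hat K$ at $x\in B(x_*,a/4)$ has $\psi_y(x)=w(x)\ge a$. Applying \eqref{maxi} to it shows that
\begin{equation}\label{hbound}
0\le\hat h\le R_1\qquad\text{on }B(x_*,a/4).
\end{equation}

\smallskip\noindent
\emph{Step 2: the slice.} Put
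\[
E:=\{y\in\hat K:y\cdot x_*\ge-a/4\},\qquad F:=\{y\in\hat K:y\cdot x_*\le-a/4\},\qquad E_0:=E\cap F .
\]
Then $0\in E$. By \eqref{hbound}, every $y\in E$ has $|y|\le R_2:=4R_1/a+1$. It also has $\psi_y(x_*)\ge3a/4$, so it satisfies \eqref{maxi}.

We check that $F$ is nonempty. Otherwise $\hat K=E$ is bounded. Since $\hat K$ is invariant under addition of the polar cone of $\Gamma$, this forces $\Gamma=\R^d$. Moreover $\hat h$ is then $R_2$-Lipschitz and $\hat h(-x_*)\le a/4$. A contact point $z$ of $K^*$ at $x_*$ has $|z|\le2/a$ and $z\cdot x_*\le-a$. Hence $\chi_z(-x_*)\ge3a/4$, and $\chi_z\ge a/2$ on a ball of constant radius about $-x_*$. This contradicts \eqref{nodent} if $C_*$ is large.

Every segment from $E$ to $F$ meets $E_0$. Therefore $\min(h_E,h_F)=h_{E_0}$ on $\R^d$, where $h_F$ may take the value $+\infty$ outside $\Gamma$. Also $\max(h_E,h_F)=\hat h$ on $\Gamma$. Consequently the function
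\[
\varphi:=h_E-h_{E_0},
\]
which is nonnegative and $2R_2$-Lipschitz on $\R^d$, equals $\hat h-h_F$ on $\Gamma$. Taking $g=h_F$ in \eqref{vi}, we obtain
\begin{equation}\label{cut}
\ip{w}{\varphi}\le\ip{\xi}{\varphi}.
\end{equation}
If $\varphi(v)>0$, then $h_F(v)<h_E(v)$, so $\sup_{y\in\hat K}y\cdot v=h_E(v)$ is finite. This is possible only for $v\in\bar\Gamma$. As $\{\varphi>0\}$ is open, we conclude that
\begin{equation}\label{supp}
\varphi(v)>0\quad\Longrightarrow\quad v\in\Gamma\ \text{ and }\ \hat h(v)=h_E(v).
\end{equation}

\smallskip\noindent
\emph{Step 3: the slice acts locally.} We show that there is a constant $R_3$ such that
\begin{equation}\label{local}
v\in\Gamma_1,\ \varphi(v)>0\quad\Longrightarrow\quad|v|\le R_3 .
\end{equation}
By \eqref{supp}, some $y\in E$ is a contact point of $\hat K$ at $v$. The convex function $x\mapsto\hat h(x)-y\cdot x$ vanishes at $v$ and is at most $C_1:=R_1+3R_2$ on $B(x_*,a/4)$. It is therefore at most $C_1$ on $B(x_1,a/8)\subset\Gamma_1$, where $x_1:=(x_*+v)/2$.

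Put $R':=R_1+3$ and suppose that $|v-x_*|\ge2R'$. The point of the segment $[x_*,v]$ at distance $R'$ from $x_*$ lies in $\Gamma_1$ but not in $R_1B$, so $\psi_y\le0$ there by \eqref{maxi}. Since $\psi_y$ is concave and $\psi_y(x_*)\ge3a/4$,
\[
-\psi_y(x_1)\ge\frac{3a}{4}\Big(\frac{|v-x_*|}{2R'}-1\Big).
\]
The right side exceeds $C_1+1$ if $|v|$ exceeds a suitable constant $R_3$. In that case let $z$ be a contact point of $K^*$ at $x_1$. Then
\[
\chi_z(x)=-\psi_y(x_1)+(z-y)\cdot(x-x_1)-\big(\hat h(x)-y\cdot x\big)\ge1
\]
on a half of $B(x_1,a/8)$. For large $C_*$ this contradicts \eqref{nodent}, and \eqref{local} follows.

\smallskip\noindent
\emph{Step 4: the signal and the noise.} We have $\varphi(x_*)\ge a/4$, so $\varphi\ge a/8$ on a ball of constant radius about $x_*$ contained in $B(x_*,a)$. On this ball $w\ge a$ by \eqref{norm}. The ball lies in $\Gamma_1$, so by homogeneity both bounds hold at every design point in the cone that it generates. By \eqref{D2}, \eqref{frame} and \eqref{mustar},
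\begin{equation}\label{signal}
\ip{w_+}{\varphi}\ge c_1\mu_*
\end{equation}
for a constant $c_1>0$. By \eqref{local} we may apply \eqref{N} to $\varphi/(R_2R_3)$ with $Q=R_3\bar B$. Since $T(Q)\le CT_*$, this gives
\begin{equation}\label{small}
\ip{\xi}{\varphi}\le C\eps T_*\sqrt{\mu_*}=C\beta\mu_* .
\end{equation}

\smallskip\noindent
\emph{Step 5: the negative part of $w$.} It remains to show that $\ip{w_-}{\varphi}$ is small. Let
\[
I:=\{i:\varphi(u_i)>0\},\qquad R_4:=2R_2(R_3+1),\qquad U:=\{v\in\Gamma:\hat h(v)<R_4\}.
\]
The set $U$ is open and convex. For $i\in I$, it follows from \eqref{frame}, \eqref{supp} and \eqref{local} that $1\le|u_i|\le R_3$ and that the segment $[u_i,2u_i]$ lies in $U$. Put $s_i:=\min\{1,\dist(u_i,U^c)\}$. By \eqref{supp}, $\varphi$ vanishes at all points of $U^c$ of length at most $R_3+1$. Since $\varphi$ is Lipschitz,
\begin{equation}\label{phis}
\varphi(u_i)\le Cs_i\qquad(i\in I).
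\end{equation}

We first bound $w_-(u_i)$. Fix $\gamma\in(0,1/2)$ and put $\bar s:=(n\mu_*)^{-1/3}$. By convexity, $\hat h\le\hat h(u_i)+\gamma R_4$ on $B(u_i,\gamma s_i)$. If $z$ is a contact point of $K^*$ at $u_i$, it follows that $\chi_z\ge-w(u_i)-\gamma R_4$ on a half of this ball. When $s_i\ge\bar s$, Lemma~\ref{dent}(b) applies with $r=\gamma s_i/2$ and $\theta\ge c(\gamma s_i)^{d-1}\ge c\gamma^2s_i^2$, because $\theta n\mu_*\ge c\gamma^2(n\mu_*)^{1/3}$ exceeds any fixed power of $\log n$. We obtain
\[
w_-(u_i)\le\gamma R_4+C_\gamma\beta\,\frac{\log(e/s_i)}{s_i}.
\]
When $s_i<\bar s$ we use Lemma~\ref{dent}(a), noting that $\sigma t\le\beta\sqrt{n\mu_*}\le\sqrt{n\mu_*}$. Together with \eqref{phis}, these bounds give
\begin{equation}\label{prod}
\varphi(u_i)\,w_-(u_i)\le
\begin{cases}
C\gamma+C_\gamma\beta\log(e/s_i)&\text{if }s_i\ge\bar s,\\
C\bar s\sqrt{n\mu_*}\,(\log n)^4&\text{if }s_i<\bar s .
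\end{cases}
\end{equation}

Next we show that small values of $s_i$ are rare:
\begin{equation}\label{layer}
\#\{i\in I:s_i\le r\}\le Cr\,n\mu_*\qquad\text{for }\bar s\le r\le1 .
\end{equation}
For $r=1$ this is \eqref{D1} with $Q=R_3\bar B$. Let $r<1$. Among the directions $u_i/|u_i|$ of the points being counted, choose a maximal $r$-separated subset, and let $m$ be its size. Since $\lambda U^c\subset U^c$ for $\lambda\ge1$, each of the corresponding segments $[u_i,2u_i]$ lies within distance $2r$ of $\partial U$. The $r/2$-neighborhoods of these segments are disjoint, and each has volume at least $cr^{d-1}$. They lie within $3r$ of $\partial U$ and inside a ball of constant radius. As $U$ is convex, their total volume is at most $Cr$. Hence $m\le Cr^{2-d}$.

The points being counted are thus covered by $m$ convex sectors of $R_3\bar B$ with apex $0$, each of volume at most $Cr^{d-1}$. By \eqref{D1}, each sector contains at most $C(r^{d-1}n\mu_*+\log n)\le Cr^{d-1}n\mu_*$ design points. This proves \eqref{layer}.

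Summing \eqref{prod} over dyadic ranges of $s_i$ and using \eqref{layer}, we find
\[
\ip{w_-}{\varphi}\le\big\{C\gamma+C_\gamma\beta+C(n\mu_*)^{-1/6}(\log n)^4\big\}\mu_* .
\]
Combining this with \eqref{cut}, \eqref{signal} and \eqref{small} yields
\[
c_1\le C\gamma+C_\gamma/C_*+C(n\mu_*)^{-1/6}(\log n)^4 .
\]
Choose first $\gamma$ small, then $C_*$ large, and finally $n_0$ large. In view of \eqref{mustar}, we have a contradiction.
\end{proof}

We can now finish the proof of Theorem~\ref{upper}. Work in a frame for $M_0$, with $D_0$ and $x_0=\tau u$ as in Lemma~\ref{extremal}. Let $x\in B(x_0,a/4)$, and let $y$ be a contact point of $\hat K$ at $x$, so that $\psi_y(x)=w(x)$. If $w(x)\ge D_0$, Lemma~\ref{caps}(c) shows that $M_y$ contains a ball of constant radius. Then $V:=\mu(M_y)/\mu_0\ge c$ and $y$ is admissible. By Proposition~\ref{key} and \eqref{Tcomp},
\[
C_*\eps\ge\Phi(y)\ge\frac{c\,w(x)\sqrt{V\mu_0}}{t(1+\log_+V)}\ge\frac{c\,w(x)\sqrt{\mu_0}}{t}.
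\]
In view of \eqref{mu0} and $D_0\le\delta/a$, we conclude that
\begin{equation}\label{above}
w\le C\delta\qquad\text{on }B(x_0,a/4).
\end{equation}

Now let $z$ be a contact point of $K^*$ at $x_0$. By Lemma~\ref{caps}(b), $f(x)-z\cdot x\le D_0$ on $B(x_0,a/4)$. So \eqref{above} gives $\chi_z\ge-C\delta$ on that ball, while $\chi_z(x_0)=-w(x_0)$. By concavity, $\chi_z\ge(-w(x_0)-C\delta)/2$ on $B(x_0,a/8)$. Lemma~\ref{dent}(b) with $M=M_0$ yields
\[
-w(x_0)\le C\delta+Ct\eps/\sqrt{\mu_0}\le C\delta .
\]
Hence $|w(u)|=|w(x_0)|/\tau\le C\delta$. The bound on the mean squared error follows by integrating the tail and using $\omega(u,t\eps)\le t\,\omega(u,\eps)$. \qed

\subsection{Proof of Theorem \ref{lower}}

Take $y_0$ from Lemma~\ref{extremal} with $s=t\eps$. By \eqref{mu0} and Lemma~\ref{caps}(a), $\|(\psi_{y_0})_+\|_n\le C_2t\eps$ for a constant $C_2=C_2(\Lambda)\ge1$. The function $g:=f+(\psi_{y_0})_+/C_2$ is a convex combination of $f$ and $\max(f,y_0\cdot v)$, so it lies in $\Hs$. It satisfies $g(u)-f(u)=\omega(u,t\eps)/C_2$ and $\|g-f\|_n\le t\eps$.

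The two mean vectors are thus at Euclidean distance at most $t\sigma$. Every test between them errs with probability at least $\P\{Z>t/2\}$ under one of the two. Testing by whether $\tilde h$ is closer to $f(u)$ or to $g(u)$ proves the first claim with $c=1/(2C_2)$. The choice $t=1$ gives the lower bound on $R_n$, and Theorem~\ref{upper} gives the last inequality. \qed

\subsection{Proof of Theorem \ref{fail}}

By scaling we take $\sigma=1$. Statements about probabilities tending to one, and $O_{\P}$ bounds, are uniform over $\Lambda$-regular designs. We use two lemmas from Appendix~\ref{app}.

\begin{lemma}\label{interior}
Let $A'\subset A''$ be concentric spherical caps with distinct radii, or let both be the whole sphere. For large $n$, for $\nu=P$ and $\nu=P_n$, and for every support function $h$,
\[
\sup_{A'}|h|\le C\,\|h1_{A''}\|_{L^2(\nu)},
\]
where the constants may also depend on the radii.
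\end{lemma}

\begin{lemma}\label{multi}
Fix $k\ge1$ and $\alpha>0$. For $e$ in the unit sphere $S^k\subset\R^{k+1}$ and $n^{-\alpha}\le r\le n^{-\alpha/2}$, let $b_{e,r}$ be functions with $\|b_{e,r}\|_n\asymp r^k$. Call $(e,r)$ and $(e',r')$ separated if $|e-e'|\ge r+r'$, and suppose that $b_{e,r}b_{e',r'}=0$ in that case. Let $\mathcal B$ be the set of sums of the $b_{e,r}$ over pairwise separated families. Then, with probability tending to one,
\[
\sup_{b\in\mathcal B}\ip{\xi}{b}\ge c\,\eps\sqrt{\log\log n}.
\]
\end{lemma}

\emph{The case $d\ge5$.} Let $K^*=\{0\}$, $k=d-1$ and $\alpha=1/(2k)$. The function $\psi_{e,r}(v):=(1+r^2/4)\,e\cdot v-|v|$ has height $r^2/4$ and a cap of measure of order $r^k$. On the sphere it is positive only within distance $r$ of $e$. By Lemma~\ref{caps}(a), the functions $b_{e,r}:=r^{k/2-2}(\psi_{e,r})_+$ satisfy the assumptions of Lemma~\ref{multi}.

Since $r^{k/2-2}\le1$, each $|v|+b_{e,r}(v)$ is a support function. So is $|v|+b(v)$ for $b\in\mathcal B$, being a maximum of such functions. It is at most $2$ on the sphere. Taking $g=\hat h+|\cdot|+b$ in \eqref{vi} gives $\ip{\xi}{1+b}\le2\sup_S|\hat h|$. Since $\ip{\xi}{1}=O_{\P}(\eps)$, with probability tending to one
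\begin{equation}\label{big}
\sup_{A_1}|\hat h|\ge c\,\eps\sqrt{\log\log n},
\end{equation}
where in this case we set $A_1=A_2=A_3=S$.

If $d\ge6$, take instead $r=n^{-\alpha}$ and a separated family of pairs $(e,r)$ whose size is of order $r^{-k}$. Let $b$ be the sum of those $(\psi_{e,r})_+$ whose inner product with $\xi$ is positive. These inner products are independent normal variables with standard deviations of order $\eps r^{2+k/2}$. The same argument gives \eqref{big} with $r^{2-k/2}=n^{(d-5)/(4d-4)}$ in place of $\sqrt{\log\log n}$.

\smallskip
\emph{The case $d=4$.} Write $v=(v',v_4)$, and let $K^*$ be the convex hull of $0$ and $\{(x,-1):|x|\le1\}$. Then $f(v)=\max(0,|v'|-v_4)$. Let $A_1,A_2,A_3$ be the closed spherical caps about $(0,0,0,1)$ with angular radii $\pi/16,\pi/8,\pi/4$. Note that $f=0$ on $A_3$.

We first bound $\ip{\xi}{w}$. Since $\|w\|_n\le\|\xi\|_n$, Lemma~\ref{interior} shows that $\hat K\subset CB$ with probability tending to one. The support functions of convex subsets of $CB$ have sup-norm entropy at most $Cx^{-3/2}$ at scale $x$ \citep{Bro}. By Dudley's entropy bound, the expected supremum of $\ip{\xi}{h-f}$ over those with $\|h-f\|_n\le\gamma$ is at most $C\eps\gamma^{1/4}$. With $\gamma$ constant this gives $\|w\|_n^2\le\ip{\xi}{w}=O_{\P}(n^{-1/2})$. We may therefore apply it again with $\gamma=n^{-1/5}$, and obtain
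\begin{equation}\label{df}
\ip{\xi}{w}=O_{\P}(\eps\,n^{-1/20}).
\end{equation}

Let $k=2$, $\alpha=1/50$ and $\eta:=n^{-1/25}/8$, so that $\eta\le r^2/8$ for all $r$ in the range of Lemma~\ref{multi}. Define
\[
f_0(v):=\max(-\eta v_4,\,|v'|-v_4),\qquad\ell_{e,r}(v):=\frac{2\eta}{r^2}(e\cdot v'-v_4),\qquad b_{e,r}:=\frac{(\ell_{e,r}-f_0)_+}{\eta}.
\]
On the sphere, $0\le f-f_0\le\eta1_{A_3}$ and $\ell_{e,r}\le f$. Hence $0\le b_{e,r}\le1_{A_3}$. At $v=(x,1)$ with $|x|\le1$, positivity of $b_{e,r}$ requires $1-e\cdot x<r^2/2$, which implies $|x-e|<r$. Conversely, $b_{e,r}(x,1)\ge1/2$ if $1-e\cdot x\le r^2/4$ and $|x|\le1-r^2/8$. Both of these regions of the unit ball of $\R^3$ have volume of order $r^4$. Thus $\|b_{e,r}\|_n\asymp r^2$ by Lemma~\ref{caps}(a), and Lemma~\ref{multi} applies.

For $b\in\mathcal B$, the function $g:=f_0+\eta b$ is the maximum of $f_0$ and finitely many $\ell_{e,r}$. It is therefore a support function, and $0\le f-g\le\eta1_{A_3}$ on the sphere. By \eqref{vi},
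\[
\ip{\xi}{f_0-f}+\eta\ip{\xi}{b}=\ip{\xi}{g-f}\le\ip{\xi}{w}+\ip{w}{g-f}\le\ip{\xi}{w}+\eta\sup_{A_3}\hat h_- .
\]
Divide by $\eta$, and use \eqref{df}, Lemma~\ref{multi} and $\ip{\xi}{f_0-f}=O_{\P}(\eta\eps)$. It follows that $\sup_{A_3}\hat h_-\ge c\eps\sqrt{\log\log n}$ with probability tending to one. A contact point $y$ of $\hat K$ at the center of $A_1$ satisfies $|y|\le C\sup_{A_1}|\hat h|$, and $\hat h\ge-|y|$ on the sphere. So \eqref{big} holds in this case too.

\smallskip
\emph{Conclusion.} In both cases $f=0$ on $A_3$. By \eqref{big} and Lemma~\ref{interior}, $\int_{A_2}\E\,w^2\,dP\ge c\eps^2\log\log n$, with the stated improvement for $d\ge6$. Hence some $u\in A_2$ has the asserted risk.

For this $u$, Lemma~\ref{interior} gives $|h(u)-f(u)|\le C\|h-f\|_{L^2(\nu)}$ for every support function $h$. With $\nu=P$ this shows that $\omega(u,\eps)\le C\eps$. With $\nu=P_n$ and $\rho:=|h(u)-f(u)|$, it shows that the likelihood ratio test between $f$ and $h$ yields an estimator whose risk under both is at most $\rho^2\exp(-c\rho^2/\eps^2)\le C\eps^2$. Thus $R_n(K^*,u)\le C\eps^2$. \qed

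\subsection{Proofs of Proposition \ref{geom} and the corollaries}

\begin{proof}[Proof of Proposition \ref{geom}]
For $x\in Q$ we have $\psi_y(x)+\psi_y(u-x)\ge\psi_y(u)-4\osc(Q)=:H$. If $H>0$, then $\psi_y\ge H/2$ on at least half of $Q$. So $\|(\psi_y)_+\|_P^2\ge\int_{\Gamma_1}(\psi_y)_+^2\,d\mu\ge H^2\mu(Q)/8$. This proves the upper bound on $\omega$.

For the converse, use Lemma~\ref{extremal} and take $Q=B(u/2,a/2)$ in a frame for $M_0$. This ball lies in $\Gamma_1$ and in $(2\tau)^{-1}B(x_0,a)$. Hence $\osc(Q)\le D_0/(2\tau)\le C\delta$ and $\mu(Q)\asymp s^2/\delta^2$.

Finally, if $K^*$ lies in a ball of radius $R$, then \eqref{flat} applies with $F$ a ball of radius $r\le1$ and $\delta=2Rr$. Optimizing over $r$ gives \eqref{worst}.
\end{proof}

In the three corollaries, Theorem~\ref{upper} applies in every direction by Remark~\ref{mild}.

\begin{proof}[Proof of Corollary \ref{grid}]
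Write $k=k_*(i)$ and $u=u_i$. It suffices to show that $\omega(u,\eps)\le C\sigma/\sqrt{k+1}$. For $k=0$ this follows from \eqref{cond}, so let $k\ge1$. Let $e$ be a unit vector orthogonal to $u$, and put $\tau_j:=\tan(2\pi j/n)$. By Lemmas 2.1 and A.2 in the 2015 arXiv version of \citet{CGW}, we have $k\le n/16$ and
\[
\frac1{k+1}\sum_{j=0}^k\Big\{\frac{f(u+\tau_je)+f(u-\tau_je)}{2}-f(u)\Big\}\le\frac{6(\sqrt2-1)\sigma}{\sqrt{k+1}}.
\]
(In their notation the left side is $U_k(\theta_i)-h_{K^*}(\theta_i)$, which is at most $\Delta_k(\theta_i)$.) All terms are nonnegative, so some term with $j\ge k/2$ is at most twice the right side. By convexity, \eqref{flat} then applies with $F=[-\tau_j,\tau_j]e$ and $\delta=C\sigma/\sqrt{k+1}$. Since $\tau_j\ge\pi k/n$, the claim follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{haus}]
Translate so that $K^*\subset R\bar B$. Apply Theorem~\ref{upper} with $t=C\sqrt{\log n}$ at the points of a $(1/n)$-net of the sphere, and bound $\omega(u,t\eps)$ by \eqref{worst}. The function $w$ is Lipschitz with constant $2R+\ell_H(\hat K,K^*)$. Hence $\ell_H(\hat K,K^*)$ is at most twice the maximum of $|w|$ over the net plus $4R/n$, and $R/n\le\eps$.
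\end{proof}

\begin{proof}[Proof of Corollary \ref{poly}]
It suffices to bound $\int\omega(u,\eps)^2\,dP(u)$. Intersect the normal cones at the vertices of $\Pi$ with the coordinate orthants, and triangulate. This divides $\R^d$ into at most $Cv_\Pi$ simplicial cones, by Euler's formula when $d=3$, and $h_\Pi$ is linear on each.

Consider one of these cones, with unit generators $e_1,\dots,e_d$, and put $m:=|\det(e_1,\dots,e_d)|$. For a unit vector $u=\sum_j\lambda_je_j$ in it, let $Q:=\{\sum_j\lambda_j'e_j:0\le\lambda_j'\le\lambda_j\}$. This set is symmetric about $u/2$, and it lies in the unit ball because $e_i\cdot e_j\ge0$. Also $\osc(Q)\le\ell_H(K^*,\Pi)$. Proposition~\ref{geom} and \eqref{cond} give
\[
\omega(u,\eps)^2\le C\ell_H^2(K^*,\Pi)+C\min\Big(\sigma^2,\frac{\eps^2}{m\prod_j\lambda_j}\Big).
\]
We have $1\le\sum_j\lambda_j\le\sqrt d$, and the image of $P$ restricted to the cone under $u\mapsto\lambda/\sum_j\lambda_j$ has density at most $Cm$ on the standard simplex. At each point of the simplex some coordinate is at least $1/d$. The integral of the last term over the cone is therefore at most
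\[
C\eps^2\int_{[0,1]^{d-1}}\min\Big(nm,\frac1{x_1\cdots x_{d-1}}\Big)dx\le C\eps^2\log^{d-1}(e+nm).
\]
The numbers $m$ of all the cones sum to at most $C$, and $x\mapsto\log^{d-1}(e+x)$ is concave on $[0,\infty)$ for $d\le3$. Jensen's inequality completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem[B\'ar\'any and Larman(1988)]{BL}
B\'ar\'any, I. and D.~G. Larman (1988). Convex bodies, economic cap coverings, random polytopes. \emph{Mathematika} 35, 274--291.

\bibitem[Bellec(2018)]{Bel}
Bellec, P.~C. (2018). Sharp oracle inequalities for least squares estimators in shape restricted regression. \emph{Ann. Statist.} 46, 745--780.

\bibitem[Boucheron et~al.(2005)]{BBL}
Boucheron, S., O.~Bousquet, and G.~Lugosi (2005). Theory of classification: a survey of some recent advances. \emph{ESAIM Probab. Stat.} 9, 323--375.

\bibitem[Bronshtein(1976)]{Bro}
Bronshtein, E.~M. (1976). $\varepsilon$-entropy of convex sets and functions. \emph{Siberian Math. J.} 17, 393--398.

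\bibitem[Caffarelli(1990)]{Caf}
Caffarelli, L.~A. (1990). Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation. \emph{Ann. of Math.} 131, 135--150.

\bibitem[Cai et~al.(2018)]{CGW}
Cai, T.~T., A.~Guntuboyina, and Y.~Wei (2018). Adaptive estimation of planar convex sets. \emph{Ann. Statist.} 46, 1018--1049. arXiv:1508.03744.

\bibitem[Cai and Low(2015)]{CL}
Cai, T.~T. and M.~G. Low (2015). A framework for estimation of convex functions. \emph{Statist. Sinica} 25, 423--456.

\bibitem[Cator(2011)]{Cator}
Cator, E. (2011). Adaptivity and optimality of the monotone least-squares estimator. \emph{Bernoulli} 17, 714--735.

\bibitem[Chen and Wellner(2016)]{CW}
Chen, Y. and J.~A. Wellner (2016). On convex least squares estimation when the truth is linear. \emph{Electron. J. Stat.} 10, 171--209.

\bibitem[Dudley(1999)]{Dud}
Dudley, R.~M. (1999). \emph{Uniform Central Limit Theorems}. Cambridge University Press.

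\bibitem[D\"umbgen et~al.(2004)]{DFJ}
D\"umbgen, L., S.~Freitag, and G.~Jongbloed (2004). Consistency of concave regression with an application to current-status data. \emph{Math. Methods Statist.} 13, 69--81.

\bibitem[Gardner et~al.(2006)]{GKM}
Gardner, R.~J., M.~Kiderlen, and P.~Milanfar (2006). Convergence of algorithms for reconstructing convex bodies and directional measures. \emph{Ann. Statist.} 34, 1331--1374.

\bibitem[Ghosal and Sen(2017)]{GhS}
Ghosal, P. and B.~Sen (2017). On univariate convex regression. \emph{Sankhy\=a A} 79, 215--253.

\bibitem[Gregor and Rannou(2002)]{GR}
Gregor, J. and F.~R. Rannou (2002). Three-dimensional support function estimation and application for projection magnetic resonance imaging. \emph{Int. J. Imaging Syst. Technol.} 12, 43--50.

\bibitem[Groeneboom et~al.(2001)]{GJW}
Groeneboom, P., G.~Jongbloed, and J.~A. Wellner (2001). Estimation of a convex function: characterizations and asymptotic theory. \emph{Ann. Statist.} 29, 1653--1698.

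\bibitem[Guntuboyina(2012)]{G12}
Guntuboyina, A. (2012). Optimal rates of convergence for convex set estimation from support functions. \emph{Ann. Statist.} 40, 385--411.

\bibitem[Guntuboyina and Sen(2015)]{GS}
Guntuboyina, A. and B.~Sen (2015). Global risk bounds and adaptation in univariate convex regression. \emph{Probab. Theory Related Fields} 163, 379--411.

\bibitem[Han and Wellner(2016)]{HW}
Han, Q. and J.~A. Wellner (2016). Multivariate convex regression: global risk bounds and adaptation. arXiv:1601.06844.

\bibitem[Kur et~al.(2024)]{KGGS}
Kur, G., F.~Gao, A.~Guntuboyina, and B.~Sen (2024). Convex regression in multidimensions: suboptimality of least squares estimators. \emph{Ann. Statist.} 52. arXiv:2006.02044.

\bibitem[Kur et~al.(2020)]{KRG}
Kur, G., A.~Rakhlin, and A.~Guntuboyina (2020). On suboptimality of least squares with application to estimation of convex bodies. \emph{Conference on Learning Theory}. arXiv:2006.04046.

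\bibitem[Mammen(1991)]{Mam}
Mammen, E. (1991). Nonparametric regression under qualitative smoothness assumptions. \emph{Ann. Statist.} 19, 741--759.

\bibitem[Peng(2026)]{Peng}
Peng, J. (2026). Sup-norm convergence rates of nonparametric least squares estimators via local perturbations. arXiv:2612.09358.

\bibitem[Prince and Willsky(1990)]{PW}
Prince, J.~L. and A.~S. Willsky (1990). Reconstructing convex sets from support line measurements. \emph{IEEE Trans. Pattern Anal. Mach. Intell.} 12, 377--389.

\bibitem[Schneider(2014)]{Sch}
Schneider, R. (2014). \emph{Convex Bodies: The Brunn--Minkowski Theory} (second ed.). Cambridge University Press.

\bibitem[Seijo and Sen(2011)]{SS}
Seijo, E. and B.~Sen (2011). Nonparametric least squares estimation of a multivariate convex regression function. \emph{Ann. Statist.} 39, 1633--1657.

\bibitem[Talagrand(2005)]{Tal}
Talagrand, M. (2005). \emph{The Generic Chaining}. Springer.

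\end{thebibliography}

\appendix
\section{Additional technical results and proofs}\label{app}

\begin{proof}[Proof of Lemma \ref{reg}]
In \eqref{D1} we may assume that $Q$ is bounded and, after a slight enlargement, that it has interior. By the theorems of Rogers--Shephard and John, $Q$ lies in an origin-centered ellipsoid $\El$ with $\vol(\El)\le C\vol(Q)$. Moreover $P(\El)\le\mu(\El)$, because $V/\|V\|\in\El$ implies $V\in\El$. In \eqref{D2}, the set $A\cap\Gamma_1$ contains a simplex of comparable volume, and $A$ contains the cone generated by this simplex.

It therefore suffices to compare $P_n$ and $P$ on centered ellipsoids and on cones generated by simplices. On the circle each of these sets consists of at most two arcs, which settles the grid. In general they form a Vapnik--Chervonenkis (VC) class. Let $P'$ be the law of $u_1$. The relative deviation inequalities \citep[Theorem 5.1]{BBL} give $P_n\le2P'+C\log n/n$ and $P'\le2P_n+C\log n/n$ on this class, with probability at least $1-1/n$.
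\end{proof}

\begin{proof}[Proof of Lemma \ref{noise}]
The bound on $\max_i|\xi_i|$ is standard. Fix a centered ellipsoid $\El$ with $N:=n\mu(\El)\ge(\log n)^7$, and choose coordinates in which $\El$ is the unit ball. By \eqref{D1} it contains at most $CN$ design points. Let
\[
Z_{\El}:=\sup_\varphi\Big|\sum_{u_i\in\El}\xi_i\varphi(u_i)\Big|,
\]
where $\varphi$ ranges over the indicators of open convex cones and the support functions bounded by $1$ on $\El$. We first show that
\begin{equation}\label{EZ}
\E Z_{\El}\le C\sigma\sqrt N .
\end{equation}
The support functions have sup-norm entropy at most $Cx^{-(d-1)/2}$ at scale $x$ \citep{Bro}, so for them \eqref{EZ} follows from Dudley's entropy bound. For $d=2$, a convex cone selects a cyclic interval of design points, and Doob's inequality applies.

Let $d=3$. Project the design points in $\El$ radially onto the boundary of $[-1,1]^3$, and assign each to one face that contains its image. It suffices to treat one face. By \eqref{D1}, applied to $\conv(\{0\}\cup\tau)$, a triangle $\tau$ in the plane of this face contains at most $C(N\operatorname{area}(\tau)+\log n)$ projected points.

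An open convex cone meets the plane in an open convex set $G$. Without changing the projected points that it contains, we may assume that $G\subset(-2,2)^2$ and that its boundary is smooth and strictly convex. Parametrize $\partial G$ by the sum of arc length and turning angle. Let $G_j$ be the open inscribed polygon with $2^j$ vertices equally spaced in this parameter, starting from a fixed point. For $j\ge5$, each side of $G_j$ and the tangents at its endpoints bound a triangle of area at most $C8^{-j}$ that contains the corresponding arc. Thus $G\setminus G_j$ is covered by $2^j$ such triangles, and $G_{j+1}\setminus G_j$ is a disjoint union of $2^j$ partly open triangles of area at most $C8^{-j}$.

Let $J$ be the largest integer with $8^J\le N/\log n$. For $j\le J$, each of these triangles contains at most $CN8^{-j}$ points. Intersections of a bounded number of open or closed half-planes form a VC class. On a set of at most $CN$ points, the indicators of such a class have Euclidean covering numbers at most $(CN/x^2)^C$ at scale $x$ \citep{Dud}. By Dudley's entropy bound, the expected maximum of $|\sum\xi_i|$ over the members that contain at most $CN8^{-j}$ points is at most $C\sigma\sqrt{jN8^{-j}}$. The polygon $G_5$ contributes at most $C\sigma\sqrt N$ for the same reason. Hence the expected supremum over all $G$ is at most
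\[
C\sigma\sqrt N+C\sigma\sum_{j=5}^{J-1}2^j\sqrt{jN8^{-j}}+C\,2^J(\log n)\,\E\max_i|\xi_i|\le C\sigma\sqrt N+C\sigma N^{1/3}(\log n)^{7/6}.
\]
Since $N\ge(\log n)^7$, this proves \eqref{EZ}.

As a function of the noise, $Z_{\El}$ is $C\sqrt N$-Lipschitz. By Gaussian concentration, for any constant $C_3$ there is $C_4$ such that for all integers $k\ge1$,
\begin{equation}\label{conc}
\P\{Z_{\El}>C_4\sigma\sqrt N\,(t+k)\}\le\exp\{-C_3(t+k)^2\}.
\end{equation}

Now work in a frame for $M_0$. If $\Delta(Q)\le k$, John's theorem gives a matrix $H$ with $Q\subset H\bar B\subset\sqrt d\,Q$, and the operator norms of $H$ and $H^{-1}$ are at most $Ce^k$. Round the entries of $H$ to multiples of $ce^{-k}$, with $c$ small, and double the result. This produces an ellipsoid $\El$ with $Q\subset\El\subset3\sqrt d\,Q$, taken from a fixed family $\mathcal N_k$ of at most $e^{Ck}$ ellipsoids.

Take a union bound in \eqref{conc} over all $k$ and all $\El\in\mathcal N_k$ with $\mu(\El)\ge\mu_{\min}$. If $C_3$ is large, the total probability is at most $e^{-t^2}/2$. On the complementary event, \eqref{N} follows by taking $k=\lfloor\Delta(Q)\rfloor+1$, since $\varphi$ vanishes at the design points outside $\El$.
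\end{proof}

\begin{proof}[Proof of Lemma \ref{interior}]
Choose an intermediate cap $A$ and a constant $b\in(0,1/2)$ such that $B(x,b)$ projects radially into $A$ for $x\in A'$, and into $A''$ for $x\in A$. By \eqref{D2}, the cone generated by any ball of radius $b/2$ inside $2B$ has $\nu$-measure at least $c$. Write $N:=\|h1_{A''}\|_{L^2(\nu)}$.

For $x\in A$, convexity gives $h\ge h(x)$ on a half of $B(x,b)$. Hence $h(x)\le CN$. For $x\in A'$ it follows that $h\le CN$ on $B(x,b)$, and so $h\le(h(x)+CN)/2$ on $B(x,b/2)$. Hence $-h(x)\le CN$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{multi}]
We use the following form of Sudakov's inequality \citep[Section 2.1]{Tal}. There is a universal constant $L$ such that, if $g_1,\dots,g_m$ are $\rho$-separated in $\|\cdot\|_n$ and each nonempty set $H_l$ lies within distance $\rho/L$ of $g_l$, then
\begin{equation}\label{growth}
\E\sup_{g\in\bigcup_lH_l}\ip{\xi}{g}\ge\frac{\eps\rho}{L}\sqrt{\log m}+\min_l\,\E\sup_{g\in H_l}\ip{\xi}{g}.
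\end{equation}

Let $c_0$ and $q$ be small constants. Put $r_j:=n^{-\alpha/2}q^{j-1}$ for $1\le j\le J$, where $J\asymp\log n$ is the largest index with $r_J\ge n^{-\alpha}$. Let $N_j:=\lfloor c_0r_j^{-k}\rfloor$ and $m_j:=\lfloor N_j/J\rfloor$. We build separated families in $J$ stages, adding $m_j$ pairs $(e,r_j)$ at stage $j$.

Whatever the earlier choices, the spherical caps of radius $2r_i$ about the centers chosen at stages $i<j$ cover a fraction at most $C\sum_im_ir_i^k\le Cc_0\le1/2$ of $S^k$. The rest of the sphere therefore contains $N_j$ points that are $2r_j$-separated. By the Varshamov--Gilbert bound for sets of fixed size, there are at least $\exp(cm_j\log J)$ subsets of these points, each of size $m_j$, whose pairwise symmetric differences have at least $m_j/2$ elements. These subsets are the allowed choices at stage $j$.

Different choices at stage $j$ give sums that are $\rho_j$-separated, where $\rho_j\asymp r_j^k\sqrt{m_j}\asymp r_j^{k/2}/\sqrt J$. All later stages together add a function of norm at most $Cq^{k/2}\rho_j$, which is at most $\rho_j/L$ if $q$ is small. Applying \eqref{growth} at each stage, and noting that $\rho_j\sqrt{m_j}\asymp1/J$, we obtain
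\[
\E\sup_{b\in\mathcal B}\ip{\xi}{b}\ge c\,\eps\sum_{j=1}^J\rho_j\sqrt{m_j\log J}\ge c\,\eps\sqrt{\log J}.
\]
Every separated family has $\sum r^k\le C$, so every $b\in\mathcal B$ has $\|b\|_n\le C$. By Gaussian concentration, the supremum differs from its mean by $O_{\P}(\eps)$.
\end{proof}

\end{document}
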